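# Sample-optimal structure learning of quantum Hamiltonians on arbitrary bounded-degree graphs at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We learn a $k$-local Hamiltonian of bounded degree from copies of its Gibbs state at any fixed temperature. Neither the terms nor the interaction graph are known, and the graph may be an expander. The algorithm recovers every coefficient to within $\varepsilon$ from $O(\log n/\varepsilon^2)$ copies, which is optimal, in time $\tilde O(n^k)\,\mathrm{poly}(1/\varepsilon)$. This answers, for all bounded-degree graphs, two questions of Chen, Anshu and Nguyen. The search for the graph adapts the branching method that Iakovidis and Pensia developed for sparse PCA.

## 1. Introduction

Let $H_0$ be a real combination of non-identity Pauli strings on $n$ qubits. Each term acts on at most $k$ qubits, each qubit lies in at most $d$ terms, and all coefficients lie in $[-1,1]$. The learner knows $\beta,k,d$ and receives copies of $\rho=e^{-\beta H_0}/\operatorname{tr}e^{-\beta H_0}$.

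### Previous results

For classical spins, the graph can be learned at any temperature from $O(\log n)$ samples [Br, KM]. The quantum problem was first solved with polynomially many copies, on lattices, in [AAKS]. For fixed $\beta,k,d$, the best results I know are as follows.

- **High temperature, any graph.** $O(\log n/\varepsilon^2)$ copies suffice, both for known terms [HKT] and for unknown terms [LTW, Theorem 5.18].
- **Any temperature, lattices.** With known terms, $\tilde O(\varepsilon^{-2})\log n$ copies suffice [CAN, Theorem I.2]. Yang [Y] improves the dependence on $\beta$. Bergamaschi [Be, Theorem 5.1] learns unknown terms, assuming that the unknown graph is finite-dimensional. See also [WYC] for metastable states.
- **Any temperature, any graph, known terms.** The bounds are $\mathrm{poly}(n,\varepsilon^{-O(\beta^2)})$ copies [BLMT, N] and $2^{\mathrm{poly}(1/\varepsilon)}\log n$ copies [CAN, Theorem I.1].

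Chen, Anshu and Nguyen [CAN] ask whether the graph can be learned under the sole promise of low degree. They also ask whether near-optimal complexity is possible beyond lattices, for example on expanders.

### New result

**Theorem 1.** Fix $\beta>0$, $k\ge2$ and $d\ge1$. There is an algorithm that, given $\varepsilon,\delta\in(0,1/2)$, uses
$$O\big(\varepsilon^{-2}\log(n/\delta)\big)$$
copies of $\rho$, measured one at a time, and runs in time $\tilde O(n^k)\log(1/\delta)\,\mathrm{poly}(1/\varepsilon)$. With probability at least $1-\delta$, it outputs a Hamiltonian whose terms are all terms of $H_0$ and whose Pauli coefficients all differ from those of $H_0$ by at most $\varepsilon$.

If the terms are known, the factor $n^k$ becomes $n$.

In particular, the structure is recovered exactly when all nonzero coefficients exceed $\varepsilon$ in absolute value. The number of copies matches the lower bound of [HKT, Theorem 1.2] in $n$, $\varepsilon$ and $\delta$. On general graphs, the bound is new even when the terms are known.

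The constants depending on $\beta,k,d$ are enormous: the proof gives iterated exponentials. On lattices, the works above have much better dependence on $\beta$.

### Approach

Iakovidis and Pensia [IP] find a sparse witness in three steps:

1. Confine it to a ball of bounded radius.
2. Use a dichotomy. Either a coordinate has few large correlations, or combining many of them already gives a useful vector.
3. In the first case, branch over the few candidates.

Section 3 carries this out for Gibbs states. Our useful vector is the average of many observables correlated with the current set of qubits. This average is almost conserved, so we can reweight $\rho$ by it and remain almost in equilibrium. Boundedly many reweightings remove the long-range correlations, as in correlation rounding [RT] and Bresler's potential argument [Br].

Sections 5 and 6 halve the error repeatedly, using the identifiability equation of [CAN]. Its kernel decays like $e^{-2\pi|t|}$, while on an expander the light cone can grow much faster. We overcome this in two ways. For fitting coefficients, we magnify the error to constant size. For finding weak terms, we show that terms joining distant regions do not see the growth.

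## 2. Preliminaries

Put $H=\beta H_0=\sum_P h_PP$ and $b=\max(1,\beta)$, so that $\rho\propto e^{-H}$. "Constant" and "bounded" allow dependence on $\beta,k,d$ and on parameters already fixed. They never allow dependence on $n$, $H$, $\delta$ or the current accuracy $\eta$.

We write $\|\cdot\|$ for the operator norm and $\|G\|_\infty$ for the largest absolute Pauli coefficient. We put $Y^G(t)=e^{itG}Ye^{-itG}$.

Measuring each qubit in a random Pauli basis on $O(\xi^{-2}\log(n/\delta))$ copies estimates all Pauli expectations of bounded weight to within $\xi$, with probability $1-\delta$ [HKP]. Each estimate can be computed on demand by one scan of the copies.

### Inner products

Let $LY=[H,Y]$. This map is self-adjoint for the inner product $\langle X,Y\rangle=\operatorname{tr}(X^\dagger\rho^{1/2}Y\rho^{1/2})$, whose norm we denote by $\|\cdot\|_\rho$. We have
$$\langle X,e^{L/2}Y\rangle=\operatorname{tr}(\rho X^\dagger Y),\qquad \langle X,e^{-L/2}Y\rangle=\operatorname{tr}(\rho YX^\dagger).\tag{1}$$

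Put $\|Y\|_\pm^2=\langle Y,e^{\pm L/2}Y\rangle$. All three norms are at most $\|Y\|$, and
$$\|Y\|_\rho^2\le\|Y\|_+\|Y\|_-,\quad \|Y^\dagger\|_+=\|Y\|_-,\quad \|VY\|_+\le\|V\|\|Y\|_+,\quad \|YV\|_-\le\|V\|\|Y\|_-.$$
Jensen's inequality for the spectral measures of $L$ gives
$$\|Y\|_\rho^2\ge\|Y\|_+^2\,e^{-\|LY\|_+/(2\|Y\|_+)},\qquad \|Y\|_+^2\ge\|Y\|_-^2\,e^{-\|LY\|_-/\|Y\|_-}.\tag{2}$$

The next lemma is a variant of the faithfulness bounds in [AAKS, CAN].

**Lemma 2.**

(a) Let $V_j,V_j'$ for $j\le N$ have norm at most 1. Suppose $\|\sum_jV_jYV_j'\|_-\ge c_0>0$, and that $\|LY\|_+$ and all $\|L(V_jY)\|_-$ are at most $C_0$. Then $\|Y\|_\rho\ge c(N,c_0,C_0)>0$.

(b) Suppose $\|Y\|,\|LY\|\le C_0$ and $\|Y-X\|\le c_0$, where $X$ acts on $s$ qubits and $\|X\|\ge2c_0>0$. Then $\|Y\|_\rho\ge c(s,c_0,C_0)>0$.

*Proof.* (a) Some $j$ has $\|V_jY\|_-\ge c_0/N$. The second inequality in (2) bounds $\|V_jY\|_+$, and hence $\|Y\|_+$, from below. Now apply the first inequality.

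(b) Choose unit vectors on the $s$ qubits with $\langle v|X|u\rangle=\|X\|$. Let $V_j=|j\rangle\langle v|$ and $V_j'=|u\rangle\langle j|$, where $j$ runs over a basis. The map $Z\mapsto\sum_jV_jZV_j'=I\otimes\langle v|Z|u\rangle$ does not increase operator norms, and it sends $X$ to $\|X\|I$. So (a) applies. ∎

### Locality

A multiset of Pauli strings is *tame* if each string has weight at most $k$ and each qubit lies in at most $3d$ of them. A *tame Hamiltonian* is a real combination of such a family with coefficients at most $3b$ in absolute value. Its graph joins qubits that share a term. A graph *contains* a string if the support of the string is a clique.

Let $G$ be tame, and let $O$ have bounded norm and bounded support size. The Lieb–Robinson bound [HK] says that for every $\mu$ there is $v$ such that $\|[P,O^G(t)]\|\le Ce^{v|t|-\mu\operatorname{dist}_G(P,O)}$ for all Pauli strings $P$. Balls grow at most exponentially. So for every $\lambda\ge1$ there are $C,v$ such that every tame family $\mathcal F$ satisfies
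$$\sum_{P\in\mathcal F:\ \operatorname{dist}_G(P,O)\ge r}\|[P,O^G(t)]\|^{1/2}\le Ce^{v|t|-\lambda r}.\tag{3}$$
The same holds without the square root. We take $\lambda=1$ unless stated otherwise.

For two tame families we also have
$$\sum_{P,P'}\|[P',[P^G(s),O^G(t)]]\|\le Ce^{C(|s|+|t|)}.\tag{4}$$
Indeed, each summand is at most $2\|[P,O^G(t-s)]\|$. It is also at most $C\|[P',P^G(s)]\|+C\|[P',O^G(t)]\|$. Take the geometric mean of these bounds and apply (3), first in $P'$ and then in $P$.

Duhamel's formula reads
$$O^{G'}(t)-O^G(t)=i\int_0^t[G'-G,O^G(s)]^{G'}(t-s)\,ds.\tag{5}$$
Together with (3) and (4), it has two consequences.

**Smoothness.** If $E$ and $G+uE$ are tame, the first two $u$-derivatives of $O^{G+uE}(t)$ have norm at most $Ce^{C|t|}$.

**Truncation.** Delete the terms of $G$ of size at most $\zeta$. In the graph of the remaining terms, keep only the terms inside the radius-$\ell$ ball around the support of $O$. The resulting $G^\circ$ satisfies
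$$\|[G-G^\circ,O^{G^\circ}(t)]\|+\|O^G(t)-O^{G^\circ}(t)\|\le Ce^{v|t|}(\zeta+e^{-\ell}).\tag{6}$$
For fixed $\ell$, the operator $O^{G^\circ}(t)$ acts on boundedly many qubits.

## 3. Finding strong terms

**Proposition 3.** Fix $\alpha>0$. From $O(\log(n/\delta))$ copies and in time $\tilde O(n^k)\log(1/\delta)$, one can find, with probability $1-\delta$, a graph of bounded degree containing every $P$ with $|h_P|\ge\alpha$.

### 3.1 A rigidity lemma

The following lemma says that a path which satisfies the Heisenberg equation when tested only against itself must really satisfy it. This is a quantitative use of energy–entropy balance [AS], related to the entropy-production method of [BCV].

**Lemma 4.** For all $\theta,C_0>0$ there are $T,\tau_0>0$ with the following property. Let $a(t)$ be a smooth Hermitian path with $\|a\|_+,\|a'\|_+,\|a''\|_+\le C_0$, and put $e(t)=La(t)+ia'(t)$. If
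$$|\operatorname{tr}(\rho\,a(s)e(t))|\le\tau_0\quad\text{for all }|s|,|t|\le T,$$
then $\|e(0)\|_\rho\le\theta$.

*Proof.* Let $T,\Omega\ge1$. Let $f(t)=\cos^2(\pi t/2T)$ on $[-T,T]$ and $f=0$ elsewhere. Put
$$Y_\omega=\int e^{-i\omega t}f(t)a(t)\,dt,\qquad u=fe+if'a.$$
Integration by parts gives $(L-\omega)Y_\omega=\int e^{-i\omega t}u(t)\,dt$.

Since $\nu^2\le\nu(e^{\nu/2}-e^{-\nu/2})$ for real $\nu$,
$$\|(L-\omega)Y_\omega\|_\rho^2\le e^{-\omega/2}\langle Y_\omega,e^{L/2}(L-\omega)Y_\omega\rangle-e^{\omega/2}\langle Y_\omega,e^{-L/2}(L-\omega)Y_\omega\rangle.$$
Taking adjoints sends $Y_\omega$ to $Y_{-\omega}$ and $L$ to $-L$. So the second term, including its sign, equals the first term evaluated at $-\omega$.

Let $\chi(\omega)=e^{-\omega^2/2\Omega^2}$ and $\gamma(t)=\int\chi(\omega)e^{-\omega/2-i\omega t}d\omega$. By (1),
$$I:=\int\chi(\omega)\|(L-\omega)Y_\omega\|_\rho^2\,d\omega\le2\operatorname{Re}\iint\gamma(t-s)f(s)\operatorname{tr}(\rho\,a(s)u(t))\,ds\,dt.$$

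The part $fe$ of $u$ contributes at most $4T\tau_0\|\gamma\|_{L^1}$.

For the other part, note that the kernel $g(s,t)=\gamma(t-s)\operatorname{tr}(\rho\,a(s)a(t))$ satisfies $g(t,s)=\overline{g(s,t)}$. Hence $if'a$ contributes
$$i\iint g(s,t)\big(f(s)f'(t)-f'(s)f(t)\big)\,ds\,dt.$$
The bracket is $O(|t-s|/T^2)$ and vanishes outside $[-T,T]^2$, and $\gamma$ has Gaussian decay. Therefore $I\le C_\Omega(T\tau_0+1/T)$.

Let $p$ be the density of $N(0,\Omega^{-2})$. Then
$$\int p(t)u(t)\,dt=\frac1{2\pi}\int\chi(\omega)(L-\omega)Y_\omega\,d\omega,$$
and by Cauchy–Schwarz this has $\rho$-norm at most $C_\Omega\sqrt I$.

For Hermitian $X$ we have $\|X\|_\rho\le\|X\|_+$ and $\|LX\|_\rho^2\le8\|X\|_+^2$, because $\nu^2\le8\cosh(\nu/2)$. So $u$ is Lipschitz in $\|\cdot\|_\rho$, with a constant depending only on $C_0$. Since $u(0)=e(0)$,
$$\|e(0)\|_\rho\le C/\Omega+C_\Omega(T\tau_0+1/T)^{1/2}.$$
Choose $\Omega$, then $T$, then $\tau_0$. ∎

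### 3.2 The search

The parameters $r,\tau,m$ are fixed in Section 3.3. Put $N=(kd)^{r+1}$ and $J=\lceil4^{N+1}/\tau^2\rceil$.

Given a set $B$ of at most $N$ qubits, we compute a candidate set $\Gamma(B)$ by exploring a binary tree to depth $J$. Each node holds a set $U$ disjoint from $B$ and a positive operator $W$ acting on $U$. At the root, $U=\emptyset$ and $W=I$. Define
$$M=(W/\operatorname{tr}\rho W)^{1/2},\qquad \langle Y\rangle_W=\operatorname{tr}(\rho MYM),$$
$$\operatorname{Cov}_W(O,Q)=\langle OQ\rangle_W-\langle O\rangle_W\langle Q\rangle_W.$$

At each node, do the following.

1. For every Pauli string $O$ on $B$, and every Pauli string $Q$ of weight at most $k-1$ avoiding $B\cup U$, estimate $\operatorname{Cov}_W(O,Q)$ to within $\tau$. Call $Q$ *heavy for $O$* if the estimate has absolute value at least $2\tau$.
2. For each $O$, greedily collect heavy strings with disjoint supports. Stop when there are $m$ of them or none can be added. Put all their qubits into $\Gamma(B)$.
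3. If some $O$ received $m$ strings, choose one such $O$ and set $Z=\frac1m\sum_{j\le m}\pm Q_j$, using the signs of the estimates. Create two children with operators $W_\pm=W(1\pm Z/2)$, adding the support of $Z$ to $U$. Otherwise call the node *quiet*.

The set $\Gamma(B)$ has bounded size. Each $W$ is a bounded combination of Pauli strings of bounded weight, and $\operatorname{tr}\rho W\ge2^{-J}$. So a single table of Pauli expectations, with constant accuracy, supplies all the estimates. Assume that this table is accurate.

**Lemma 5.** The tree has a quiet node. At that node $U\subseteq\Gamma(B)$, and $|\operatorname{Cov}_W(O,Q)|\le3\tau$ for all Pauli strings $O$ on $B$ and all $Q$ of weight at most $k-1$ avoiding $B\cup\Gamma(B)$.

*Proof.* Consider the potential $\sum_O\langle O\rangle_W^2\in[1,4^N]$, where $O$ runs over the Pauli strings on $B$. At a split, put $\pi_\pm=(1\pm\langle Z\rangle_W/2)/2$. Then $\pi_++\pi_-=1$ and
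$$\langle O\rangle_{W_\pm}-\langle O\rangle_W=\pm\operatorname{Cov}_W(O,Z)/(4\pi_\pm).$$
These increments have $\pi$-mean zero, and the chosen $O$ has $\operatorname{Cov}_W(O,Z)\ge\tau$. So the $\pi$-average of the potential rises by at least $\frac{\tau^2}{16}(\pi_+^{-1}+\pi_-^{-1})\ge\tau^2/4$.

Following the better child, we reach a quiet node in fewer than $J$ steps. The covariance bound follows from maximality in step 2. ∎

**Lemma 6.** Fix $J$. At every node, $\|LM\|\le C$ with $C$ independent of $m$. As $m\to\infty$, we have, uniformly, $\|LM\|_\pm\to0$ and $\|[M,Q]\|\to0$ for Pauli strings $Q$ of weight at most $k$.

*Proof.* Each $Z$ averages $m$ strings with disjoint supports, so $\|[Z,Q]\|\le2|\operatorname{supp}Q|/m$ for every Pauli string $Q$. Also, $LZ$ and $L^2Z$ are combinations of strings of weight at most $3k$, with bounded sum of absolute coefficients. Hence $\|[Z',LZ]\|\le C/m$ for any two such averages $Z,Z'$.

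Up to a bounded scalar, $M$ is a product of at most $J$ commuting factors $(1\pm Z/2)^{1/2}$. Their power series converge geometrically. The Leibniz rule therefore gives
$$\|LM\|,\ \|L^2M\|\le C,\qquad \|[M,Q]\|,\ \|[M,LM]\|\le C/m.$$
By (1),
$$\|LM\|_\rho^2\le\langle M,2L\sinh(L/2)M\rangle=\operatorname{tr}(\rho[M,LM])\le C/m.$$
Now (2), applied to $Y=LM$, forces $\|LM\|_+\to0$. Finally, $\|LM\|_-=\|LM\|_+$ because $LM$ is anti-Hermitian. ∎

### 3.3 The search makes progress inside a bounded ball

Fix a qubit $x$. Let $\Lambda$ be its ball of radius $r+1$ in the graph of $H$, so that $|\Lambda|\le N$.

**Lemma 7.** There are constants $r,\tau,m$, depending on $\alpha$, with the following property. Suppose $x\in B\subseteq\Lambda$, and some term $P_*$ acting on $x$, with $|h_{P_*}|\ge\alpha$, is not supported in $B$. Then $\Gamma(B)$ meets $\Lambda\setminus B$.

*Proof.* Suppose not, and take a quiet node. Its operator $M$ acts outside $\Lambda$, and $\|M\|_\pm=1$.

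Write each term meeting $B$ as $P=P_B\otimes Q_P$, where $Q_P$ acts outside $B$. Define the mean-field Hamiltonian
$$F=\sum_{P\text{ meets }B}h_P\langle Q_P\rangle_W\,P_B.$$
It is tame, and its graph is a subgraph of the graph of $H$. Let $A$ be a Pauli operator at $x$ that anticommutes with $P_*$, and put $X=[H-F,A]$. We bound $\|MX\|_\rho$ from below and from above.

*Lower bound.* The operator $X$ acts on at most $kd$ qubits, all in $\Lambda$. Its coefficient at $P_*A$ shows that $\|X\|\ge2\alpha$. The operators $V_j,V_j'$ from the proof of Lemma 2(b) give
$$\sum_jV_jMXV_j'=\|X\|M.$$
Moreover,
$$L(MX)=(LX)M+X(LM),\qquad L(V_jMX)=(LM)V_jX+M\,L(V_jX).$$
Once $\|LM\|_\pm\le1$, the first has bounded $+$ norm and the second has bounded $-$ norm, with bounds independent of $r,\tau,m$. Lemma 2(a) gives $\|MX\|_\rho\ge c$, where $c>0$ is independent of $r,\tau,m$.

*Upper bound.* Write $A_t=A^F(t)$, which acts on $B$. The path $a(t)=MA_t$ is Hermitian. It satisfies the derivative bounds of Lemma 4 with $C_0$ depending only on $b,k,d$. Take $T,\tau_0$ from that lemma with $\theta=c/3$. We have
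$$e(t)=(LM)A_t+M\sum_{P\text{ meets }B}h_P[P_B,A_t]\,(Q_P-\langle Q_P\rangle_W).$$
For $|s|,|t|\le T$, split $\operatorname{tr}(\rho\,a(s)e(t))$ into three parts.

- *Terms $P$ not supported in $\Lambda$.* These lie at distance more than $r$ from $x$. Once $\|[M,Q_P]\|\le1$, each contributes at most $3b\|[P_B,A_t]\|$. By (3), the total is at most $Ce^{vT-r}$. Choose $r$ to make this at most $\tau_0/3$.
- *Terms $P$ supported in $\Lambda$.* Here $Q_P$ avoids $B\cup\Gamma(B)$, and the contribution is $h_P\operatorname{Cov}_W(A_s[P_B,A_t],Q_P)$. Expand the first argument in Pauli strings. By Lemma 5, the total is at most $6bdN4^N\tau$. Choose $\tau$ to make this at most $\tau_0/3$. This fixes $J$.
- *The term $(LM)A_t$.* It contributes at most $\|LM\|_++\|[LM,A_t]\|$. Since $[M,A_t]=0$,
$$[LM,A_t]=[LA_t,M]=\sum_Ph_P[P_B,A_t][Q_P,M].$$
By Lemma 6, the contribution is at most $\tau_0/3$ for large $m$.

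Lemma 4 now gives $\|(LM)A+MX\|_\rho\le c/3$. Also,
$$\|(LM)A\|_\rho^2\le\|LM\|\,\|LM\|_-\to0\quad\text{as }m\to\infty.$$
So $\|MX\|_\rho<c$ for large $m$, a contradiction. ∎

*Proof of Proposition 3.* Start from $B=\{x\}$. Whenever $|B|<N$, branch to $B\cup\{y\}$ for each $y\in\Gamma(B)$. Let $S_x$ be the union of all sets reached. It has bounded size.

Consider a reached set that is maximal among those contained in $\Lambda$. By Lemma 7, it contains the support of every term at $x$ of size at least $\alpha$.

Join $x$ and $y$ when $y\in S_x$ and $x\in S_y$. This graph has the required properties. For each $x$ we visit boundedly many nodes, and each node needs $O(n^{k-1})$ estimates. ∎

## 4. A measurable residual

Fix $\Omega\ge1$, and let $p$ be the density of $N(0,\Omega^{-2})$, extended to an entire function. For a single-qubit Pauli operator $A$ and a tame $G$, define
$$\tilde A^G(z)=\int p(s-z)A^G(s)\,ds,$$
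$$R_G(O,t)=\operatorname{tr}\rho\big(O\tilde A^G(t+i/2)-\tilde A^G(t-i/2)O\big).$$
We suppress the dependence of $R_G$ on $A$.

Since $\tilde A^H(t\pm i/2)=e^{\mp L/2}\tilde A^H(t)$, equation (1) gives $R_H=0$. So if $G=H+\eta E$ with $E$ tame, (3) and (5) give, for every operator $O$,
$$|R_G(O,t)|+|\partial_tR_G(O,t)|\le C_\Omega\,\eta\,e^{v|t|}\|O\|.\tag{7}$$

Let $\Phi(z)=\langle O^\dagger,e^{-izL}\tilde A^G(z)\rangle$. This is a finite combination of exponentials $e^{-i\nu z}$ with $\nu$ real. By (1),
$$\Phi(t+\tfrac i2)-\Phi(t-\tfrac i2)=R_G(O^H(t),t),\qquad i\Phi'(t)=\big\langle O^\dagger,[H-G,\tilde A^G(t)]^H(-t)\big\rangle.\tag{8}$$

The kernel $\kappa(t)=\frac\pi2\operatorname{sech}^2(\pi t)$ has Fourier transform $\nu/(2\sinh(\nu/2))$. Checking each exponential separately gives the identifiability equation of [CAN]:
$$\langle O^\dagger,[H-G,\tilde A^G(0)]\rangle=\int\kappa(t)R_G(O^H(t),t)\,dt.\tag{9}$$

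**Lemma 8.** Fix $w$, $\Omega$ and a known graph $\mathcal G$ of bounded degree. For each qubit $x$, take boundedly many known triples $(G,A,t)$, where $G$ is tame with all terms contained in $\mathcal G$, $A$ acts at $x$, and $t$ is bounded.

Then $O(\xi^{-2}\log(n/\delta))$ copies suffice to estimate $R_G(O,t)$ to within $\xi$ for all triples and all Pauli strings $O$ of weight at most $w$, with probability $1-\delta$. Each copy needs $n\,\mathrm{poly}(1/\xi)$ gates. Each estimate is computed by one scan of the copies.

*Proof.* Let $G_r$ consist of the terms of $G$ inside the $\mathcal G$-ball of radius $r$ around $x$. Write $\tilde A^G$ as the telescoping sum of $\tilde A^{G_0}$ and the differences $\tilde A^{G_r}-\tilde A^{G_{r-1}}$. Since $\tilde A^G(\bar z)=\tilde A^G(z)^\dagger$, this gives
$$R_G(O,t)=i\sum_{r\ge0}\operatorname{tr}\rho\,(Y_r\otimes O_r).$$
Here $Y_r$ is Hermitian and acts on the ball, and $O_r$ is the part of $O$ outside the ball.

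By (3), (5) and the Gaussian decay of $p$, we have $\|Y_r\|\le C_\lambda e^{-\lambda r}$ for *every* $\lambda$. So levels $r>\lambda^{-1}\log(C_\lambda'/\xi)$ contribute at most $\xi/2$ in total, and we drop them.

Let $g$ be the degree of $\mathcal G$. At level $r$, measure a copy as follows.

1. Make each qubit a centre independently with probability $\frac12(g+1)^{-2r}$.
2. For each centre whose ball meets no other centre's ball, measure a random one of its possible observables $Y_r$. There are at most $C(4(g+1)^r)^w$ of these.
3. Measure every remaining qubit in a random Pauli basis.

Any given $Y_r\otimes O_r$ is measured with probability at least $e^{-C_1(r+1)}$, where $C_1$ does not depend on $\lambda$. By the Chernoff and Hoeffding bounds and a union bound,
$$C\,e^{C_1r}\big\lceil(2^re^{-\lambda r}/\xi)^2\big\rceil\log(2^rn/\delta)$$
copies give error at most $\xi2^{-r-3}$ for all of them, with failure probability at most $\delta2^{-r-1}$. For a large constant $\lambda$, the sum over the retained levels is $O(\xi^{-2}\log(n/\delta))$.

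It remains to implement the measurements. Each retained ball has $\mathrm{poly}(1/\xi)$ qubits. Hamiltonian simulation and linear combination of unitaries give a block encoding of $Y_r$ with bounded normalization [GSLW]. Phase estimation then measures $Y_r$ with bias at most $\xi2^{-r-3}$, using $\mathrm{poly}(1/\xi)$ gates. We clip its output to the known bound on $\|Y_r\|$. ∎

## 5. Halving the error on a candidate graph

We combine the residual with the stationarity condition $\operatorname{tr}\rho[H,S]=0$, used for learning in [BAL]. The point of the next lemma is that its constants do not depend on $\eta$.

**Lemma 9.** There are constants $\Omega,w,\ell,\tau,\zeta_0>0$ with the following property. Let $0<\eta\le1$ and $G=H+\eta E$, where $E$ is $k$-local, has at most $2d$ terms per qubit, and satisfies $\|E\|_\infty\le2b$. Let $\mathcal G$ be any graph containing all terms of $H$ and of $E$ of size above $\zeta_0$.

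Suppose that for every Pauli operator $A$ at $x$, and every Pauli string $S$ of weight at most $w$ in the $\mathcal G$-ball of radius $\ell$ around $x$,
$$|\operatorname{tr}\rho[G,S]|\le\tau\eta,\qquad|R_G(S,0)|\le\tau\eta.\tag{10}$$
Then $|E_P|\le1/4$ for every $P$ acting on $x$.

*Proof.* Otherwise, for some $A$, the operator $X=[E,A]$ has norm at least $1/2$. Lemma 2(b) gives $\|X\|_\rho\ge c$.

We magnify the error. For a constant $u_0\in(0,1]$, put $u=\max(\eta,u_0)$ and $F=H+uE$. By (3), $\|[E,\tilde A^F(0)-A]\|\le C/\Omega$. Apply (9) to $F$ with $O=X^\dagger$. Since $|R_F(O^H(t),t)|\le C_\Omega$ for all $t$, we get, for every $T\ge1$,
$$c^2\le\frac C\Omega+\frac1{u_0}\Big(C_\Omega e^{-2\pi T}+\sup_{|t|\le T}|R_F(O^H(t),t)|\Big).\tag{11}$$

Fix $|t|\le T$, and put
$$O_t=(O^H(t))^F(-t),\qquad Y=O_t\tilde A^F(i/2)-\tilde A^F(-i/2)O_t.$$
Then $R_F(O^H(t),t)=\operatorname{tr}\rho Y^F(t)$ and $R_F(O_t,0)=\operatorname{tr}\rho Y$. So $R_F(O^H(t),t)=D_1+D_2+D_3$, where
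$$D_1=\operatorname{tr}\rho(Y^F(t)-Y),\qquad D_2=R_F(O_t,0)-\tfrac u\eta R_G(O_t,0),\qquad D_3=\tfrac u\eta R_G(O_t,0).$$

*The term $D_2$.* It vanishes if $u=\eta$. Otherwise $\eta<u=u_0$. The function $s\mapsto R_{H+sE}(O_t,0)$ vanishes at $0$. By smoothness, its second derivative is at most $C_\Omega\|O_t\|=C_\Omega\|X\|$. Hence $|D_2|\le C_\Omega u_0^2$, with a constant independent of $T$.

*Local approximations.* Fix $\xi\in(0,1)$. Drop the small terms of $X$, cut off the Gaussian integrals, and apply (6) to each evolution in turn. This gives operators $O^\circ$ and $Y^\circ$ within $\xi$ of $O_t$ and $Y$.

Apply (6) once more to get $F^\circ$ such that $Y_s=(Y^\circ)^{F^\circ}(s)$ satisfies $\|[F-F^\circ,Y_s]\|\le\xi$ for $|s|\le T$.

If $\zeta_0$ is small enough, all the terms kept are contained in $\mathcal G$. So for suitable constants $w$ and $\ell$, each of $O^\circ$ and $Y_s$ acts on at most $w$ qubits, all within $\mathcal G$-distance $\ell$ of $x$. These constants do not depend on the degree of $\mathcal G$.

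*The term $D_3$.* Apply (7) to $O_t-O^\circ$ and (10) to the Pauli expansion of $O^\circ$. This gives $|D_3|\le C_\Omega(\xi+4^w\tau)$.

*The term $D_1$.* For the strings in (10), we have $|\operatorname{tr}\rho[F,S]|=\frac u\eta|\operatorname{tr}\rho[G,S]|\le\tau$. Hence
$$|\partial_s\operatorname{tr}\rho Y_s|=|\operatorname{tr}\rho[F^\circ,Y_s]|\le\xi+C_\Omega4^w\tau.$$
By (5), $\|Y^F(t)-Y_t\|\le(1+T)\xi$. Thus $|D_1|\le C_\Omega T(\xi+4^w\tau)$.

Substituting these bounds into (11) gives
$$c^2\le C/\Omega+C_\Omega u_0+C_\Omega u_0^{-1}\big(e^{-2\pi T}+T\xi+T4^w\tau\big).$$
Choose, in order, $\Omega$, $u_0$, $T$, $\xi$ (which fixes $\zeta_0,w,\ell$), and $\tau$. The right side becomes smaller than $c^2$, a contradiction. ∎

Call $K$ *$\eta$-good* if all its terms are terms of $H$ and $\|H-K\|_\infty\le b\eta$. Call a graph *adequate* for $(K,\eta)$ if it contains every term of $K$ and every $P$ with $|h_P-K_P|>\zeta\eta$. The constant $\zeta\le\zeta_0$ is fixed in the next proof.

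**Proposition 10.** Let $\eta\le1$. Given an $\eta$-good $K$ and an adequate graph $\mathcal G$ of bounded degree, one can find an $(\eta/2)$-good Hamiltonian with probability $1-\delta$. This takes $O(\eta^{-2}\log(n/\delta))$ copies and time $\tilde O(n)\log(1/\delta)\,\mathrm{poly}(1/\eta)$. The constant $\zeta$ does not depend on the degree of $\mathcal G$.

*Proof.* Let $\ell'>\ell$ be a constant. For each $x$, list all $k$-local $\Theta$ such that:

- each qubit lies in at most $d$ terms;
- the coefficients lie in $\zeta\mathbb Z\cap[-b,b]$;
- the terms are contained in $\mathcal G$ and lie in the ball of radius $\ell'$ around $x$.

Each list has bounded size. For each $G=K+\eta\Theta$, estimate the quantities in (10) to within $\tau\eta/3$, using Pauli measurements and Lemma 8. Accept $G$ if all the estimates have absolute value at most $2\tau\eta/3$.

*Accepted candidates are accurate.* Put $E=\Theta-(H-K)/\eta$. Adequacy gives the graph hypothesis of Lemma 9. So an accepted $G$ satisfies $|G_P-h_P|\le\eta/4$ for all $P$ acting on $x$.

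*Some candidate is accepted.* Restrict $(H-K)/\eta$ to the allowed terms and round toward zero. For this $\Theta$, every $P$ meeting the ball of radius $\ell'-1$ has $|E_P|\le\zeta$. Hence
$$|\operatorname{tr}\rho[G,S]|=\eta|\operatorname{tr}\rho[E,S]|\le C\zeta\eta.$$
Since $\mathcal G$ contains the terms of $G$, equations (3) and (5) give
$$|R_G(S,0)|=|R_G(S,0)-R_H(S,0)|\le C(\zeta+e^{-\ell'})\eta.$$
Here $C$ is independent of $\zeta$, $\ell'$ and $\mathcal G$. Choose $\zeta$ and $\ell'$ to make both bounds at most $\tau\eta/3$.

*The new estimate.* Read each coefficient from an accepted candidate at the first qubit of its support. Replace it by zero if its absolute value is at most $\eta/4$. Only terms of $H$ survive, and every error is at most $\eta/2$. ∎

## 6. Finding weak terms

Proposition 3 supplies adequate graphs while $\eta$ is above any fixed constant. We now treat small $\eta$.

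**Proposition 11.** There is a constant $\eta_0>0$ with the following property. Given an $\eta$-good $K$ with $\eta\le\eta_0$, one can find an adequate graph of bounded degree with probability $1-\delta$. This takes $O(\eta^{-2}\log(n/\delta))$ copies and time $\tilde O(n^k)\log(1/\delta)\,\mathrm{poly}(1/\eta)$.

*Proof.* Put $\Delta=(H-K)/\eta$. Unless stated otherwise, distances refer to the known graph of $K$.

**Step 1: a filtered error.** Let $q$ be the density of $N(0,\sigma^2)$, where $\sigma\le1$. Define
$$\kappa_*=(\kappa1_{[-T,T]})*q,\qquad\varphi(t)=\int_{-1/2}^{1/2}\kappa_*(t-is)\,ds,\qquad\Psi=\int\varphi(t)\Delta^K(-t)\,dt.$$
The function $\kappa_*$ is entire and has Gaussian decay on horizontal strips. Without the cutoff at $T$, taking Fourier transforms would give $\varphi=q$. Hence
$$\|\varphi-q\|_{L^1}\le C_\sigma e^{-2\pi T}.$$

**Step 2: spread-out terms survive the filter.** We claim that there are constants $\sigma,T,D_0$ with the following property. Suppose $P=P_1\otimes P_2$ has weight at most $k$, and both factors are non-identity and at distance at least $D_0$ from each other. Then
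$$|\Psi_P-\Delta_P|\le\zeta/2.\tag{12}$$

Let $\operatorname{tr}_0$ be the normalized trace, and put $\psi(t)=\operatorname{tr}_0(P^K(t)\Delta)$. Then $\Delta_P=\psi(0)$ and $\Psi_P=\int\varphi\psi$.

If a single-qubit Pauli operator $B$ anticommutes with a string $P'$, then $|\operatorname{tr}_0(ZP')|\le\frac12\|[B,Z]\|$ for every $Z$. So (3) gives $|\psi(t)|,|\psi'(t)|\le Ce^{v|t|}$. It also shows that the terms of $\Delta$ at distance at least $r$ from $P$ contribute at most $Ce^{v|t|-r}$ to $\psi(t)$.

We next show that for every $T_1$, if $D_0$ is large enough, then
$$|\psi(t)|\le bd+1\quad\text{for }|t|\le T_1.$$
Discard the distant terms of $\Delta$, at a cost of at most $1/2$. Boundedly many terms remain. So at a further cost of at most $1/2$, we may replace $P_1^K(t)$ and $P_2^K(t)$ by their truncations from (6).

For large $D_0$, these truncations have disjoint supports. They are traceless Hermitian unitaries. So their Pauli expansions $\sum_Sa_SS$ and $\sum_{S'}a'_{S'}S'$ have no identity term, and $\sum a_S^2=\sum a_{S'}'^2=1$. Each non-identity string is a tensor factor of at most $d$ terms of $\Delta$. Therefore
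$$\sum_{S,S'}|\Delta_{S\otimes S'}|\,|a_S|\,|a'_{S'}|\le\tfrac12\sum_{S,S'}|\Delta_{S\otimes S'}|\,(a_S^2+a_{S'}'^2)\le bd.$$
This proves the bound on $\psi$.

Consequently,
$$|\Psi_P-\Delta_P|\le C\sigma+(bd+1)C_\sigma e^{-2\pi T}+C\int_{|t|>T_1}(|\varphi|+q)\,e^{v|t|}\,dt.$$
Choosing $\sigma$, $T$, $T_1$ and $D_0$ in that order proves (12).

**Step 3: a signal for pairs of qubits.** For Pauli operators $A,B$ at distinct qubits $x,y$, put
$$Y_{AB}=[B,[\Psi,A]]=Y_{BA}.$$
By (3) and (4),
$$\sum_B\|Y_{AB}\|\le C,\qquad\|LY_{AB}\|\le C.\tag{13}$$
The sum runs over all single-qubit Pauli operators away from $x$.

We can approximate $Y_{AB}$ to any constant accuracy by an operator on boundedly many qubits. Keep only the terms of $\Delta$ within a constant distance $\ell_1$ of both $x$ and $y$, cut off the time integral, and apply (6).

If $\operatorname{dist}(x,y)>2\ell_1$, each kept term has two different qubits near $x$ and $y$. Every Pauli string in the approximation is then supported within bounded distance of a set consisting of $x$, $y$ and at most $k-2$ further qubits. Such strings form a known list $\mathcal O_{xy}$ of size $O(n^{k-2})$, and they have bounded weight.

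Now take $P=P_1\otimes P_2$ as in Step 2, with $|\Delta_P|>\zeta$. Choose $x$ in the support of $P_1$ and $y$ in the support of $P_2$. Choose $A$ and $B$ to anticommute with $P$. Then
$$\|Y_{AB}\|\ge4|\Psi_P|\ge2\zeta.$$
Lemma 2(b), with an approximation of accuracy $\zeta/2$, gives $\|Y_{AB}\|_\rho\ge c$.

Take a second approximation $Y^\circ$, of accuracy $c/2$, and use it to fix $\ell_1$ and the lists $\mathcal O_{xy}$. Then $|\langle Y^\circ,Y_{AB}\rangle|\ge c^2/2$. Put $D=\max(D_0,2\ell_1)+1$. Expanding $Y^\circ$ in Pauli strings shows that, whenever $\operatorname{dist}(P_1,P_2)\ge D$,
$$|\langle O,Y_{AB}\rangle|\ge c'\quad\text{for some }O\in\mathcal O_{xy},\tag{14}$$
where $c'>0$ is a constant.

**Step 4: measuring the signal.** We estimate all the numbers $\langle O,Y_{AB}\rangle$ with $O\in\mathcal O_{xy}$ to within $c'/3$. Use Section 4 with a new value of $\Omega$, and put
$$O'=O\tilde B^H(i/2)-\tilde B^H(-i/2)O.$$
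Moving $\rho^{1/2}$ past $\tilde B^H(0)$ shows that $\langle O'^\dagger,Z\rangle=\langle O,[\tilde B^H(0),Z]\rangle$ for every $Z$.

Apply (8) with $G=K$ and the operator $O'$. Integrate against $\kappa_*$ and shift the contour:
$$\frac1\eta\int\kappa_*(t)R_K(O'^H(t),t)\,dt=\int\varphi(t)\big\langle O'^\dagger,[\Delta,\tilde A^K(t)]^H(-t)\big\rangle\,dt.\tag{15}$$
By (4) and (5), replacing the $H$-evolution on the right by the $K$-evolution costs at most $C_\Omega\eta$. The right side then becomes
$$\big\langle O,[\tilde B^H(0),[\Psi,\tilde A^K(0)]]\big\rangle.$$
By (3), this is within $C/\Omega$ of $\langle O,Y_{AB}\rangle$. Fix $\Omega$ large.

It remains to estimate the left side of (15). By (7), the factor $1/\eta$ causes no loss in the following operations, each of which costs an arbitrarily small constant:

- cut off the integral and replace it by a Riemann sum on a fixed finite grid;
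- replace $H$ by $K$ in $O'^H(t)$, which is allowed when $\eta_0$ is small;
- truncate the resulting operator using (6).

We obtain a known combination of boundedly many numbers $R_K(S,t)/\eta$. Its coefficients are bounded, each $S$ is a Pauli string of bounded weight, and each $t$ lies on the grid. Lemma 8, with $\xi$ a small constant times $\eta$, estimates all these numbers at once. There are $O(n^k)$ estimates to compute.

**Step 5: the graph.** Form $\mathcal G'$ from the graph of $K$ by joining $x$ and $y$ whenever one of their estimates has absolute value at least $2c'/3$. Every added pair has some $\|Y_{AB}\|\ge c'/3$. So $\mathcal G'$ has bounded degree, by (13).

Suppose $|\Delta_P|>\zeta$ and the support of $P$ has $\mathcal G'$-diameter greater than $kD$. Then $P$ splits into two non-identity factors at $\mathcal G'$-distance greater than $D$. Their distance in the graph of $K$ is also greater than $D$. By (14), an edge of $\mathcal G'$ joins them, a contradiction.

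Hence joining all pairs at $\mathcal G'$-distance at most $kD$ gives an adequate graph of bounded degree. ∎

## 7. Proof of Theorem 1

Start with $K=0$, which is 1-good. Let $j_*$ be the least integer with $b2^{-j_*}\le\beta\varepsilon$. For $j=0,\dots,j_*-1$, put $\eta=2^{-j}$ and run the following on fresh copies.

1. Find an adequate graph. If $\eta>\eta_0$, use Proposition 3 with $\alpha=\zeta\eta_0$ and add the graph of $K$. Otherwise use Proposition 11.
2. Replace $K$ by the $(\eta/2)$-good Hamiltonian from Proposition 10.

Output $K/\beta$. If every round succeeds, the output has the stated support and accuracy.

Allow failure probability $\delta2^{j-j_*}$ in round $j$. These probabilities sum to less than $\delta$. The total number of copies is
$$O\Big(\sum_{j<j_*}4^j\big(\log(n/\delta)+j_*-j\big)\Big)=O\big(\varepsilon^{-2}\log(n/\delta)\big).$$
The time bound follows from the three propositions. If the terms are known, their graph is always adequate, so step 1 can be omitted. ∎
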